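\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\sX}{\mathsf X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sa}{\mathsf a}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\HS}{\mathrm{HS}}
\title[Mass non-concentration in negative curvature]{Mass non-concentration and a Liouville component for eigenfunctions on surfaces of variable negative curvature}
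\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $M$ be a smooth closed connected surface with curvature between $-\kappa_2^2$ and $-\kappa_1^2<0$. Every semiclassical measure of Laplace eigenfunctions on $M$ is at least $\kappa_1/(\kappa_1+\kappa_2)$ times Liouville measure. More precisely, its Liouville component accounts for at least half of its mean Lyapunov exponent. This proves a fixed fraction of the quantum unique ergodicity conjecture for every negatively curved metric on a surface. It implies both Rivi\`ere's entropy bound and the full support theorem of Dyatlov, Jin and Nonnenmacher for these metrics.

At high frequency, the $L^2$ mass of each sign outside a nodal tube is bounded below in every open set by a fixed multiple of the area of that set. The same holds for the scaled integral of the squared gradient over the nodal set.
\end{abstract}
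\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected surface whose curvature satisfies $-\kappa_2^2\le K\le-\kappa_1^2$, where $0<\kappa_1\le\kappa_2$. We consider real eigenfunctions
\[
 -\Delta_g\varphi=\lambda\varphi,\qquad \|\varphi\|_2=1,\qquad h=\lambda^{-1/2}.
\]
Put $Z=\{\varphi=0\}$, $T_r=\{x:d_g(x,Z)<r\}$ and $\varphi^\pm=\max(\pm\varphi,0)$. Write $X=S^*M$, $\phi_t$ for the geodesic flow, and $m$ for the Liouville probability measure on $X$.

On any closed manifold, Mukherjee \cite{Muk} compared the total mass of $\varphi$ with the mass of $\varphi^\pm$ away from $Z$ and with the gradient on $Z$. These comparisons take place at the wavelength scale and do not say where on the manifold the mass lies. On the round sphere all of it can collapse onto a great circle. We show that in negative curvature a fixed part of the mass is spread evenly.

\subsection{A lower bound by Liouville measure}
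A probability measure $\mu$ on $X$ is a \emph{semiclassical measure} if $\langle\operatorname{Op}_h(b)\varphi,\varphi\rangle\to\int b\,d\mu$ for all $b\in C_c^\infty(T^*M)$ along some sequence of eigenfunctions with $h\to0$. Such a measure is invariant under $\phi_t$, and its projection to $M$ is the weak limit of $\varphi^2\,dV_g$. Let $U\colon X\to[\kappa_1,\kappa_2]$ be the geodesic curvature of the unstable horocycles. The mean positive Lyapunov exponent of $\mu$ is $\chi(\mu)=\int U\,d\mu$.

\begin{theorem}[The Liouville component]\label{thm:main}
Every semiclassical measure satisfies
\begin{equation}\label{eq:main}
 \mu\ \ge\ \frac{\chi(\mu)}{2\chi(m)}\,m
 \qquad\text{and}\qquad
 \mu\ \ge\ \frac{\kappa_1}{\kappa_1+\kappa_2}\,m .
\end{equation}
In particular, for every open set $\Omega\subset M$,
\begin{equation}\label{eq:open}
 \liminf_{\lambda\to\infty}\int_\Omega\varphi^2\,dV_g
 \ \ge\ \frac{\kappa_1}{\kappa_1+\kappa_2}\,\frac{\Vol_g(\Omega)}{\Vol_g(M)} .
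\end{equation}
\end{theorem}

Shnirelman, Zelditch and Colin de Verdi\`ere proved that $\mu=m$ along a subsequence of density one in any eigenbasis \cite{Sh,Ze,CdV}. Rudnick and Sarnak conjectured that $m$ is the only semiclassical measure \cite{RS}. Lindenstrauss proved this for Hecke eigenfunctions on compact congruence surfaces \cite{Li}. Theorem~\ref{thm:main} does not settle the conjecture, since it leaves room for a singular part.

For general metrics two kinds of restriction on $\mu$ have been obtained. Anantharaman showed that its entropy is positive \cite{An}. Anantharaman and Nonnenmacher gave the lower bound $1/2$ in curvature $-1$ \cite{AN}, and Rivi\`ere gave the bound $\chi(\mu)/2$ on Anosov surfaces \cite{Ri}. In the other direction, $\mu$ has full support. This was proved by Dyatlov and Jin in constant curvature \cite{DJ} and by Dyatlov, Jin and Nonnenmacher in variable curvature \cite{DJN}, using the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. These results allow $\mu$ to be entirely singular; see \cite[Section~5.5]{Non}. In negative curvature both restrictions follow from \eqref{eq:main}. For the entropy bound, recall that entropy is affine and that the entropy of $m$ is $\chi(m)$.

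Anantharaman and Silberman found a Haar component on certain locally symmetric spaces of higher rank, where measure rigidity is available \cite{AS}. For quantized cat maps, Faure, Nonnenmacher and De Bi\`evre constructed eigenstates with half their mass on a periodic orbit \cite{FND}. Faure and Nonnenmacher showed that in that model the atomic part never outweighs the Lebesgue part \cite{FN}. The first inequality in \eqref{eq:main} makes such a comparison for the whole singular part, with each part weighted by its Lyapunov exponent.

\subsection{Mass near and away from the nodal set}
The local estimates in \cite{Muk} transfer Theorem~\ref{thm:main} to the two signs and to the nodal set.

\begin{corollary}[The two signs in an open set]\label{cor:nodal}
There are $c,s>0$, depending only on $(M,g)$, such that for every open $\Omega\subset M$ and either sign,
\[
 \liminf_{\lambda\to\infty}\int_{\Omega\setminus T_{sh}}(\varphi^\pm)^2\,dV_g\ge c\Vol_g(\Omega),
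 \qquad
 \liminf_{\lambda\to\infty}h^3\!\int_{Z\cap\Omega}|\nabla\varphi|^2\,dS_g\ge c\Vol_g(\Omega).
\]
\end{corollary}

\subsection{Covariant couplings}
We follow the mass of $\varphi$ backwards and forwards for the Ehrenfest time and study the joint distribution of the two ends. Comparing these two times is also the basis of \cite{FN,AN,DJ}. Here we keep the Planck scale in the limit $h\to0$.

Let $a_t$ be the geodesic flow run at speed $1/U$. We write flows on the right. In Section~\ref{sec:geometry} we construct stable and unstable flows $n_x$ and $\bar n_y$ with
\begin{equation}\label{eq:commute}
 n_xa_t=a_tn_{e^{-t}x},\qquad \bar n_ya_t=a_t\bar n_{e^ty}.
\end{equation}
All three preserve $m'=Um/\chi(m)$. For $z=(\rho_1,\rho_2)\in X\times X$ and $w=(x,y)\in\RR^2$ put
\[
 z\cdot w=(\rho_1n_x,\rho_2\bar n_y),\qquad za_t=(\rho_1a_t,\rho_2a_t).
\]
We use the same notation for images of measures. On $L^2(\RR)$ put
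\[
 W(x,y)f(q)=e^{2\pi iyq}f(q-x),\qquad \DD_tf(q)=e^{-t/2}f(e^{-t}q),\qquad D=(2\pi i)^{-1}\partial_q .
\]

Let $\Psi$ be a measure on $X\times X$ whose values are positive operators on $L^2(\RR)$, with total mass the identity. We call $\Psi$ a \emph{covariant coupling} if the measures $\nu_f=\langle\Psi(\cdot)f,f\rangle$ satisfy
\begin{equation}\label{eq:covariant}
 \nu_{W(w)f}=\nu_f\cdot(-w),\qquad \nu_{\DD_tf}=\nu_f\,a_{-t}.
\end{equation}
We write $\nu=\nu_G$, where $G(q)=2^{1/4}e^{-\pi q^2}$. Let $\mathcal G^+$ and $\mathcal G^-$ be the sets of points whose forward and backward $a_t$-orbits, respectively, equidistribute with respect to $m'$.

\begin{theorem}[One end equidistributes]\label{thm:ends}
For every covariant coupling, $\nu$-almost every $(\rho_1,\rho_2)$ satisfies $\rho_1\in\mathcal G^+$ or $\rho_2\in\mathcal G^-$.
\end{theorem}

Section~\ref{sec:packets} deduces Theorem~\ref{thm:main} from this statement. Points outside $\mathcal G^\pm$ can have dense orbits, so the porosity used in \cite{DJ,DJN} is not available. We use instead an uncertainty principle for the Fourier transform with a random dilation (Section~\ref{sec:uncertainty}). The dilation comes from the relative position of the two ends along the flow, which we show to be nearly uniform in Section~\ref{sec:independence}.

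In variable curvature the density that governs this relative position is rough, and we have no lower bound for its double differences on a general fractal set. We first use Beurling's gap theorem to find conditional measures of full support. For such measures the rigidity theorems of Hurder--Katok and Ghys give enough oscillation (Lemma~\ref{lem:osc}).

\section{Horocycles and the area form}\label{sec:geometry}

\subsection{A change of time}
Passing to a double cover, we may assume that $M$ is oriented. Let $\sX,\sH,\sV$ be the usual frame on $X$, with $\sX$ generating $\phi_t$ and
\[
 [\sV,\sX]=\sH,\qquad[\sH,\sV]=\sX,\qquad[\sX,\sH]=K\sV .
\]
The strong unstable and stable directions are spanned by $\sY_\pm=\sH+U_\pm\sV$. Here $U_+=U>0>U_-$ solve $\sX U_\pm+U_\pm^2+K=0$, and $[\sX,\sY_\pm]=-U_\pm\sY_\pm$. The functions $U_\pm$ are $C^1$ with H\"older derivatives \cite[Section~3]{HK}. Let $\sZ=\pm\sY_-/(U_+-U_-)$, with the sign chosen so that $(\sZ,\sY_+)$ is a symplectic basis of the contact plane. Then $[\sX,\sZ]=U\sZ$.

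On the universal cover, let $u$ and $s$ be local coordinates for the forward and backward endpoints of a geodesic. We take them to be submersions with H\"older derivatives, oriented so that we can define H\"older functions $\tau^\pm$ by
\[
 \sY_+u=e^{-\tau^+},\qquad \sZ s=e^{\tau^-}.
\]
The bracket relations give $\sX\tau^\pm=U$. Hence $\Phi=\tau^+-\tau^-$ is a function of $(u,s)$. The symplectic area on the space of geodesics is $e^\Phi du\,ds$, and $m'$ is a multiple of $e^\Phi du\,ds\,d\tau^+$.

The $C^1$ flow $a_t$ adds $t$ to $\tau^\pm$. The flow $n_x$ keeps $(u,\tau^+)$ fixed, and $\bar n_y$ keeps $(s,\tau^-)$ fixed. Their parameters are given by
\begin{equation}\label{eq:parameters}
 dx=e^{\Phi-\tau^+}ds,\qquad dy=e^{\Phi+\tau^-}du .
\end{equation}
These definitions do not depend on the coordinates. They give \eqref{eq:commute} and the invariance of $m'$. Both flows are jointly H\"older for bounded times and have no closed orbits. Their generators differ from $\sZ$ and $\sY_+$ by H\"older multiples of $\sX$. This is Parry's synchronization \cite{Pa}, with horocycle flows parametrized as by Marcus \cite{Ma}.

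\subsection{Oscillation of the density}
Fix a compact coordinate box in $(u,s)$. For $s\ne s'$ put $\Phi_{s,s'}(u)=\Phi(u,s')-\Phi(u,s)$.

\begin{lemma}\label{lem:osc}
There are $C_0$ and $k_0$ such that the following holds for all $s\ne s'$ and all intervals $I$ with $|I|\le1/C_0$. For either half $I'$ of $I$, and for every $I''\subset I$ of length $2^{-k_0}|I|$,
\[
 0<\osc_I\Phi_{s,s'}\le C_0\osc_{I'}\Phi_{s,s'},\qquad
 \osc_{I''}\Phi_{s,s'}\le\tfrac1{10}\osc_I\Phi_{s,s'} .
\]
The same holds with the roles of $u$ and $s$ exchanged.
\end{lemma}

\begin{proof}
The last assertion follows by reversing the geodesics. For the first we begin with some derivatives of $U$. If $F\in C^1$ and $k\ge2$, the bounded solution of $\sX f+kUf=F$ is
\[
 f=\int_0^\infty (F\circ\phi_{-t})\,J_t^{-k}\,dt,\qquad J_t=\exp\int_0^tU\circ\phi_{-r}\,dr .
\]
It is $C^1$, because $\|d\phi_{-t}\|\le CJ_t$. Write $\sY=\sY_+$ and $Q=\sV\sY U-\frac32(\sV U)^2$. Differentiating the Riccati equation gives
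\begin{align*}
 (\sX+U)\sV U&=-\sY U,& (\sX+3U)\sY U&=-\sH K,\\
 (\sX+4U)\sY^2U&=-3(\sY U)^2-\sY\sH K,& (\sX+2U)Q&=-\sY^2U-\sV\sH K .
\end{align*}
Thus $\sY U$, $\sY^2U$ and $Q$ are, in turn, $C^1$. The same applies to $U_-$ with time reversed. Since $[\sY_\pm,\sV]=\sX-(\sV U_\pm)\sV$, we obtain
\begin{equation}\label{eq:schwarzian}
 \sY_\pm(\sV U_\pm)-\tfrac12(\sV U_\pm)^2\in C^1(X).
\end{equation}
We have $\sY_+u=(U_+-U_-)\sV u$ and $|\sZ s|=|\sV s|$. The same bracket therefore gives
\[
 \sY_+\tau^-=\Gamma_+:=-\sV U_+,\qquad
 \sY_-\tau^+=\Gamma_-:=\sV U_--\sY_-\log(U_+-U_-).
\]
As $\sY_-U_+=\sY_+U_+-(U_+-U_-)\sV U_+$, both $\Gamma_+$ and $\Gamma_--\sV U_-$ are uniformly Lipschitz along the orbits of $\sY_+$.

Consider a sequence $(s,s',I)$ with $|I|\to0$, and let $u_0$ be the left endpoint of $I$. Rescale $I$ to $[0,1]$. It suffices to show that, along a subsequence, multiples of $\Phi_{s,s'}-\Phi_{s,s'}(u_0)$ converge uniformly to a function that is not constant on any interval. The lemma then follows by compactness. In constant curvature this property follows from the formula $\Phi=-2\log|u-s|+\mathrm{const}$ in the half-plane. Assume that the curvature is not constant.

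Choose $\rho$ on the geodesic $(u_0,s)$ so that the arc $p(v)=\exp(v\sY_+)\rho$, $0\le v\le1$, lies over $I$. Since $\tau^-$ varies boundedly on this arc, $v$ and the rescaled coordinate on $I$ are uniformly bi-Lipschitz functions of each other. Let $\rho'=\exp(\epsilon\sY_-)\rho$ lie over $(u_0,s')$, and put $p'(v)=\exp(v\sY_+)\rho'$. Then $\epsilon\to0$. As $\sY_+$ is $C^1$, the displacement from $p(v)$ to $p'(v)$ is
\[
 \epsilon(A_-\sY_-+A_0\sX+A_+\sY_+)+o(\epsilon).
\]
The coefficients are uniformly Lipschitz in $v$, by the variational equation. Also $A_-\ge c>0$, since the flow of $\sY_+$ preserves the weak unstable foliation.

Consider the continuous one-form with values $U$ on $\sX$ and $\Gamma_\pm$ on $\sY_\pm$. It equals $d\tau^+$ on weak stable leaves and $d\tau^-$ on weak unstable leaves. Its integral around a closed lift of a coordinate rectangle is thus the double difference of $\Phi$, up to sign. Join $p(v)$ to $p'(v)$ by short orbits of $\sY_-$, $\sX$ and $\sY_+$, in that order, and return through $\rho'$ and $\rho$. This gives
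\[
 \pm\bigl(\Phi_{s,s'}(u(v))-\Phi_{s,s'}(u_0)\bigr)
 =\epsilon(A_-\Gamma_-+A_0U+A_+\Gamma_+)(p(v))-\epsilon\Gamma_-(\rho)-\int_0^vE+o(\epsilon),
\]
where $E=\Gamma_+\circ p'-\Gamma_+\circ p$. By \eqref{eq:schwarzian}, $E'=bE+O(\epsilon)$ with $b$ bounded. The right side is therefore
\begin{equation}\label{eq:template}
 \epsilon A_-(v)\,(\sV U_-)(p(v))+\epsilon L(v)-E(0)\Theta(v)+o(\epsilon).
\end{equation}
Here $L$ is bounded and Lipschitz, $\Theta(0)=0$ and $\Theta'\asymp1$, with constants depending only on $(M,g)$.

If $|E(0)/\epsilon|\to\infty$, division by $E(0)$ gives a strictly monotone limit. Otherwise we divide by $\epsilon$ and pass to a subsequence along which the arcs $p$ in $X$ and all terms of \eqref{eq:template} converge. Suppose that the limit is constant on $[0,1]$. Evaluation at $0$ and $1$ bounds $\lim E(0)/\epsilon$. Hence $\sV U_-$ is $C_1$-Lipschitz on the limiting arc, where $C_1$ depends only on $(M,g)$.

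Suppose only that the limit is constant on a subarc $\sigma$. For fixed $t$, any unit subarc of $\phi_t\sigma$ comes from a sequence of subintervals of $I$ on which the oscillation is $o(\epsilon)$. For these subintervals $\epsilon$ changes by a bounded factor, so the preceding argument applies with the same $C_1$. The strong unstable foliation is minimal, so these unit arcs approximate every unit unstable arc as $t\to\infty$. Thus $\sV U_-$ is uniformly Lipschitz along $\sY_+$. By the equations above it is also Lipschitz along $\sX$ and $\sY_-$, and $\sX U_-$ and $\sY_-U_-$ are $C^1$. It follows that $U_-\in C^{1,1}$.

Hurder and Katok proved that a weak stable distribution of class $C^{1,1}$ is smooth \cite[Section~3]{HK}. Ghys proved that the curvature is then constant \cite{Gh}. This contradicts our assumption.
\end{proof}

\section{Wave packets and covariant couplings}\label{sec:packets}

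\begin{proposition}\label{prop:limit}
Let $\mu$ be a semiclassical measure and put $\mu'=U\mu/\chi(\mu)$. There is a covariant coupling such that the marginals $\nu_1,\nu_2$ of $\nu$ satisfy $\nu_1a_t\to\mu'$ and $\nu_2a_{-t}\to\mu'$ weakly as $t\to+\infty$.
\end{proposition}

\begin{proof}
Put $\varepsilon=\sqrt{2\pi h}$. For $\zeta=(x_0,\xi_0)$ in a chart of $T^*M$ and $F\in\mathcal S(\RR^2)$, consider the half-density
\[
 \Lambda_\zeta F(x)=\varepsilon^{-1}e^{i\xi_0\cdot(x-x_0)/h}F((x-x_0)/\varepsilon),
\]
cut off to a fixed neighbourhood of $x_0$. We use three standard facts, for $1/2\le|\zeta|\le2$.
\begin{enumerate}
\item[(i)] For any measurable family of profiles, $\varepsilon^{-4}\int|\langle\varphi,\Lambda_\zeta F_\zeta\rangle|^2d\zeta\le C\sup_\zeta\|F_\zeta\|_{\mathcal S}^2$, where $\|\cdot\|_{\mathcal S}$ is a fixed Schwartz norm. This is Schur's test for the Gram kernel. The region $||\zeta|-1|\ge h^{1/4}$ contributes $O(h^\infty)$, by ellipticity.
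\item[(ii)] Moving $\zeta$ by $\varepsilon w$ acts on $F$ by the phase space translation by $w$. A change of chart, or the operator $e^{-it\sqrt{-\Delta_g}}$ for bounded $t$, moves $\zeta$ by the corresponding symplectic map. It acts on $F$ by the metaplectic operator of the differential of that map. This holds up to a phase, an error $O(h^{1/2})$ in $\mathcal S$ in the profile, and an error $O(h^{10})$ in $L^2$. See \cite[Chapter~4]{CR} and \cite{GUW}.
\item[(iii)] If $\zeta\mapsto F_\zeta\in\mathcal S$ is continuous and $\|F_\zeta\|_2=1$, then $\varepsilon^{-4}|\langle\varphi,\Lambda_\zeta F_\zeta\rangle|^2d\zeta\to\mu$. By (i) it suffices to consider constant $F$. The measure is then the Wigner distribution convolved with an approximate identity.
\end{enumerate}

Write $\zeta=E\rho$, with $\rho\in X$ and $E=|\zeta|$. Extend $\sX,\sY_+,\sZ$ by dilation of the fibres. Consider the symplectic basis formed by the pairs $(E^{-1/2}\sZ,E^{-1/2}\sY_+)$ and $(\sX,\partial_E)$. The Hamiltonian flow of $|\zeta|$ preserves the second pair. On passing from $\rho$ to $\rho a_t$ it multiplies the first pair by $(e^{-t},e^t)$. For $f\in\mathcal S(\RR)$, let $F_\zeta$ be the image of $f\otimes G$ under the metaplectic operator of this basis. Define $H_f\,dm$ to be the projection to $X$ of $\varepsilon^{-4}|\langle\varphi,\Lambda_\zeta F_\zeta\rangle|^2d\zeta$, using a partition of unity for the charts.

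The function $H_f$ is a nonnegative quadratic form in $f$, and $H_f\,dm\to\|f\|_2^2\,\mu$ by (iii). The propagator multiplies $\varphi$ by a phase. Facts (i) and (ii) therefore give, for some $\alpha>0$,
\begin{equation}\label{eq:husimi}
 \|H_f(\cdot\,a_t)-H_{\DD_tf}\|_1+\|H_f(\cdot\,n_{\varepsilon x})-H_{W(x,0)f}\|_1
 +\|H_f(\cdot\,\bar n_{\varepsilon y})-H_{W(0,y)f}\|_1=O(h^\alpha).
\end{equation}
This is uniform for bounded $t$, for $|x|,|y|\le\log(1/h)$, and for $f$ in a bounded subset of $\mathcal S$. For the first term we propagate for the bounded time from $\rho a_t$ back to $\rho$. For the second we first propagate for a time $O(\varepsilon|x|)$, to remove the $\sX$-component of the displacement. The remaining displacement is $\varepsilon x\sZ$ up to an error $O(\varepsilon h^\alpha)$. The third term is treated in the same way.

Let $\nu_f$ be the weak limit of the image of $H_fU\,dm/\chi(\mu)$ under
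\[
 \rho\longmapsto(\rho_1,\rho_2)=(\rho a_{\log\varepsilon},\ \rho a_{-\log\varepsilon}).
\]
By (i), a single subsequence works for all $f\in\mathcal S$. The mass of $\nu_f$ is $\|f\|_2^2$, so these limits define a measure $\Psi$ with values in the positive operators on $L^2(\RR)$. The displayed map commutes with $a_t$. It sends $\rho n_{\varepsilon x}$ to $(\rho_1n_x,\rho_2n_{\varepsilon^2x})$ and $\rho\bar n_{\varepsilon y}$ to $(\rho_1\bar n_{\varepsilon^2y},\rho_2\bar n_y)$. Since $U\,dm$ is invariant, \eqref{eq:husimi} gives \eqref{eq:covariant}.

To identify the marginals, let $\sigma_t$ be the image of $H_GU\,dm/\chi(\mu)$ under $a_t$. Then $\sigma_0\to\mu'$. For $0\le r\le1$, a Gaussian average in $x$ of $H_{W(x,0)\DD_{-r}G}$ equals a Gaussian average in $y$ of $H_{W(0,y)G}$. Indeed, we can choose bounded variances so that the corresponding averages of Wigner functions agree. The displacements $n_{\varepsilon x}$ and $\bar n_{\varepsilon x}$ move $\rho a_t$ by $O(\varepsilon|x|e^{|t|})$. For Lipschitz $b$, \eqref{eq:husimi} now gives
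\[
 |\sigma_{t+r}(b)-\sigma_t(b)|\le C_b\bigl(h^\alpha+\varepsilon e^{|t|}\bigr).
\]
Sum these bounds from time $0$ to time $\pm(\log\varepsilon+t)$, and let $h\to0$. We find that $\nu_1a_t(b)$ and $\nu_2a_{-t}(b)$ differ from $\mu'(b)$ by $O(e^{-t})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:ends}]
Averaging $\nu_1a_t$ over $0\le t\le T$ and letting $T\to\infty$ gives $\mu'\ge\nu_1(\mathcal G^+)m'$. Likewise $\mu'\ge\nu_2(\mathcal G^-)m'$. The two coefficients have sum at least one. Hence $\mu'\ge m'/2$, which is the first inequality in \eqref{eq:main}.

By ergodicity of $m$ we can write $\mu=\alpha m+(1-\alpha)\mu_0$, with $\mu_0$ a singular probability measure. The first inequality says that $\alpha\chi(m)\ge(1-\alpha)\chi(\mu_0)$. Thus $\alpha\kappa_2\ge(1-\alpha)\kappa_1$, which is the second. Every sequence of eigenfunctions with $\lambda\to\infty$ has a subsequence with a semiclassical measure, so \eqref{eq:open} follows.
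\end{proof}

We shall use a covariant coupling to produce random vectors. Let $Q$ be an operator with $\|Q\|_{\HS}=1$. There is a random pair $(z,\psi)\in(X\times X)\times L^2(\RR)$, with $\|\psi\|_2=1$, such that
\begin{equation}\label{eq:random}
 \EE\bigl[F(z)|\langle\psi,f\rangle|^2\bigr]=\int F\,d\nu_{Q^*f}
\end{equation}
for all bounded Borel $F$ and all $f$. Indeed, give $z$ the law $\tr(Q\Psi(\cdot)Q^*)$. With respect to this law, $Q\Psi(\cdot)Q^*$ has a positive density $K_z$ of trace one. For an orthonormal basis $(e_k)$, let $\psi$ be the normalization of $K_z^{1/2}e_k$ with probability $\|K_z^{1/2}e_k\|^2$.

\section{Independence of the two ends}\label{sec:independence}

We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. For real $x$ put $[x]_n=2^{-n}\lfloor2^nx\rfloor$. For $\rho\in X$, let $[\rho]_n$ be a nearest point of a fixed maximal $2^{-n}$-separated set. One variable \emph{almost determines} another if it leaves a bounded number of possible values. The conditional entropy is then $O(1)$.

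\begin{proposition}\label{prop:independent}
For every covariant coupling, $I([\rho_1]_n;[\rho_2]_n)=o(n)$ under $\nu$.
\end{proposition}

Put $\sa=a_{\log2}$. For an $\sa$-invariant probability measure $\varpi$ on $X\times X$, let $\varpi_z^+$ be its leafwise measures along $y\mapsto z\cdot(0,y)$. Let $\varpi_z^-$ be those along $x\mapsto z\cdot(x,0)$. These are Radon measures on $\RR$, defined up to a factor, whose restrictions give the conditional measures on bounded pieces of orbits. On a set of full measure they contain $0$ in their support, are translated when $z$ moves along the orbit, and are dilated by $2^{\pm1}$ under $\sa$ \cite[Theorem~6.3 and Section~7]{EL}.

\subsection{Equal averages and an invariant coupling}
For a measure $\gamma$ on $\RR^2$, let $\nu*\gamma$ be the law of $z\cdot w$ under $\nu\otimes\gamma$. Fix the standard Gaussian $\gamma_0$ and put $\bar\nu=\nu*\gamma_0$. If $\bar\nu(A)=0$, then $\Psi(A)W(w)G=0$ for almost every $w$, so $\Psi(A)=0$. Thus $\bar\nu$ and $\Psi$ have the same null sets. These are preserved by $\RR^2$ and by $a_t$.

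\begin{lemma}\label{lem:invariant}
There is an $\sa$-invariant probability measure $\varpi$ such that $\bar\nu\ll\varpi*\gamma_0$ and such that, for $\varpi$-almost every $z$, one of $\varpi_z^\pm$ has support $\RR$.
\end{lemma}

\begin{proof}
For a centred Gaussian $\gamma$, the measure $\nu_f*\gamma$ depends only on the convolution of $\gamma$ with the Wigner function of $f$, by \eqref{eq:covariant}. We can therefore choose nondegenerate centred Gaussians with $(\bar\nu\sa)*\gamma=\bar\nu*\gamma'$. As with the ball averages in \cite[Section~1.2]{Muk}, we couple the two original points by making them independent given the common averaged point. This gives random $z_0,z_1$ of law $\bar\nu$ and an integrable $w_0\in\RR^2$ with $z_1=z_0\sa\cdot w_0$. By quasi-invariance, the conditional law of $w_0$ given $z_0$ is equivalent to Lebesgue measure. The same is true given $z_1$.

Extend this to a stationary Markov chain $z_{n+1}=z_n\sa\cdot(x_n,y_n)$, $n\in\mathbb Z$. Put
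\[
 \xi_n=-\sum_{k\ge0}2^{-k}x_{n-1-k},\qquad \eta_n=\sum_{k\ge0}2^{-k-1}y_{n+k},\qquad
 \tilde z_n=z_n\cdot(\xi_n,\eta_n).
\]
By \eqref{eq:commute}, $\tilde z_{n+1}=\tilde z_n\sa$. The law $\varpi$ of $\tilde z_0$ is therefore invariant. Since $z_0$ and $\tilde z_0$ lie on the same $\RR^2$-orbit, $\bar\nu\ll\varpi*\gamma_0$.

Let $S^-(z)$ and $S^+(z)$ be the supports of the laws of $\xi_0$ and $\eta_0$ given $z_0=z$. These two variables are independent given $z_0$. Resampling $\eta_0$ thus gives another typical point on the same orbit, and shows that $S^+(z_0)\subset\eta_0+\supp\varpi^+_{\tilde z_0}$. The corresponding inclusion holds for $S^-$. It remains to prove that almost surely one of $S^\pm$ is $\RR$.

By the Markov property, $2S^+(z)$ is the smallest closed set containing $y+S^+(z\sa\cdot(x,y))$ for almost every $(x,y)$. This description is equivariant under translations. Substituting the equivariance back into it gives the behaviour under $\sa$. The reversed chain treats $S^-$ in the same way. Thus, almost everywhere,
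\begin{equation}\label{eq:supports}
\begin{aligned}
 S^+(z\cdot(x,y))&=S^+(z)-y,&\qquad S^+(z\sa)&=2S^+(z),\\
 S^-(z\cdot(x,y))&=S^-(z)-x,& S^-(z\sa)&=\tfrac12S^-(z).
\end{aligned}
\end{equation}
In particular, the sequence $2^n(S^+(z_0)-\eta_0)=S^+(z_n)-\eta_n$ is stationary. If $S^+(z_0)\ne\RR$, Poincar\'e recurrence gives a closed interval $J\not\ni0$ such that $S^+(z_0)$ misses $\eta_0+2^nJ$ for infinitely many $n>0$.

Let $A_r=\{z:S^-(z)\cap(-r,r)=\varnothing\}$. By \eqref{eq:covariant} and \eqref{eq:supports}, $\Psi(A_r)$ commutes with all $W(0,y)$. It is multiplication by a function $g_r\ge0$, and $g_{2r}(2q)=g_r(q)$. As $S^-$ is nonempty, $\Psi(A_r)\to0$ strongly as $r\to\infty$. Hence the average of $g_r$ over $(-2^{-n},2^{-n})$ tends to zero. For $|x|<r$ we also have $g_r\le g_{r-|x|}(\cdot-x)$. By Lebesgue differentiation, $g_r=0$ on $(-r,r)$. Translating, we see that $\nu_f\{S^-\cap J=\varnothing\}=0$ whenever $f$ is supported in the open interval $J$. The same holds for $S^+$ and $\hat f$.

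Apply \eqref{eq:random} with $Q$ a multiple of $(1+q^2+D^2)^{-1}$. The law of $z$ is equivalent to $\bar\nu$. The nonzero tempered distribution $T=Q^{-1}\psi$ satisfies $\EE[F(z)|\langle T,f\rangle|^2]=\int F\,d\nu_f$ for $f\in\mathcal S$. Therefore, almost surely,
\[
 \supp T\subset S^-(z),\qquad \supp\widehat T\subset S^+(z).
\]
Beurling's gap theorem \cite[Chapter~VII, Section~A]{Ko} concerns a finite complex measure that vanishes on disjoint intervals $(\alpha_n,\beta_n)\subset(1,\infty)$ with $\sum((\beta_n-\alpha_n)/\alpha_n)^2=\infty$. It says that the measure is zero if its Fourier transform vanishes on an interval. Suppose that neither of $S^\pm(z)$ is $\RR$. After a reflection if necessary, the theorem applies to the Schwartz function $(\widehat T\,\hat\theta_1)*\theta_2$ for all $\theta_1,\theta_2\in C_c^\infty$ supported near zero. Thus $T=0$, a contradiction.
\end{proof}

\subsection{Past and future}
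Partition $X$ into finitely many pieces, each relatively compact in a small coordinate box. We take their boundaries to be null for both marginals of the measure under consideration. The labels of the pieces containing $\rho_1$ and $\rho_2$ are included in every conditioning. This changes entropies by $O(1)$. Unless indicated otherwise, $u,s,\tau^\pm$ are the coordinates of $\rho_2$. The next lemma is a simple case of the entropy theory of Ledrappier and Young \cite{LY}.

\begin{lemma}\label{lem:past}
For every $\sa$-invariant probability measure there is $\theta\ge0$ such that each of
\[
 H([u]_n\mid\rho_1),\quad H([u]_n\mid s,\tau^-,\rho_1),\quad
 H([s]_n\mid\rho_1),\quad H([s]_n\mid u,\tau^+,\rho_1)
\]
is $\theta n+o(n)$. Moreover, $I\bigl([s]_n;(u,\tau^+)(\rho_1)\bigr)=o(n)$.
\end{lemma}

\begin{proof}
Fix a lift of each piece to the universal cover. Let $\gamma_{j,k}$ be the deck transformation traced by the orbit from $\rho_2\sa^j$ to $\rho_2\sa^k$, so that $\gamma_{j,l}=\gamma_{j,k}\gamma_{k,l}$. Two points of one piece are related by $\rho'=\rho\bar n_yn_xa_t$, with $x,t$ bounded and $|y|\asymp|u-u'|$. Then
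\begin{equation}\label{eq:separation}
 \rho'\sa^j=\rho\sa^j\,\bar n_{2^jy}\,n_{2^{-j}x}\,a_t .
\end{equation}
For $j\ge0$ the lifts are at bounded distance precisely when $2^jy$ is bounded. Hence $\gamma_{0,n}$ and $[u]_n$ almost determine each other. So do $\gamma_{-n,0}$ and $[s]_n$. The $\sigma$-algebra of $\rho_1$ is invariant, and so $H(\gamma_{0,n}\mid\rho_1)=H(\gamma_{-n,0}\mid\rho_1)$ is subadditive. Let $\theta$ be its growth rate. This gives the first and third assertions.

Let $\mathcal A^k_j$ consist of $\rho_1$ together with the label, $[s]_{Ck}$ and $[\tau^-]_k$ of $\rho_2\sa^j$. Here $C$ is large in terms of the H\"older exponent of $\Phi$. For two points with the same $\mathcal A_0^k$ and $\gamma_{0,j}$ we have $y=O(2^{-j})$, $x=O(2^{-Ck})$ and $t=O(2^{-k})$. By \eqref{eq:separation}, these data almost determine $\mathcal A_j^k$, uniformly in $j$ and $k$. The chain rule and invariance give
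\[
 \theta ln\le H(\gamma_{0,ln}\mid\rho_1)\le O(k)+l\bigl(H(\gamma_{0,n}\mid\mathcal A_0^k)+O(1)\bigr).
\]
Divide by $l$, let $l\to\infty$, and then let $k\to\infty$. We get $H(\gamma_{0,n}\mid s,\tau^-,\rho_1)\ge\theta n-O(1)$, which proves the second assertion. Reversing time gives the fourth.

The same argument applies to the coordinates of both points together, with no conditioning on $\rho_1$. It shows that the two values of $[s]_n$ have mutual information $o(n)$ with the two values of $(u,\tau^+)$. This contains the last assertion.
\end{proof}

\subsection{The flow direction}
Going around a coordinate rectangle produces a displacement along the flow. We use this to show that the flow coordinate has full entropy. The argument is modelled on the high entropy method of Einsiedler and Katok \cite{EK}, and averages over scales as in Hochman and Shmerkin \cite{HS}.

\begin{lemma}\label{lem:flow}
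Let $\varpi$ be an $\sa$-invariant probability measure with $\supp\varpi_z^+=\RR$ almost everywhere. Then
\[
 I\bigl((u,\tau^+)(\rho_1);\ ([s]_n,[\tau^-]_n)\bigr)=o(n).
\]
\end{lemma}

\begin{proof}
We first show that the law of $s$ given $(u,\tau^+,\rho_1)$ has no atoms. Apply the ergodic theorem to the positive function $\log(\varpi_z^+[-2,2]/\varpi_z^+[-1,1])$. It shows that $\varpi_z^+$ has positive local dimension at $0$. By the density theorem this persists when $\varpi$ is restricted to an invariant set of positive measure. By Fatou's lemma, $\theta>0$ for every such restriction. Now consider the invariant set where the leafwise measure along $n_x$ in the second factor has an atom at $0$. On restricting to it we would get $H([s]_n\mid u,\tau^+,\rho_1)=o(n)$. By Lemma~\ref{lem:past}, this set is null.

Until the last paragraph of the proof, everything is conditional on $\rho_1$. Take $n'=Cn$ with $C$ large, and write $\Phi_n=[\Phi]_n$. Put
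\[
 \hat u=[u]_{n'},\qquad \hat s=[s]_{n'},\qquad \sigma=[\tau^+]_n,\qquad \tau=\sigma-\Phi_n(\hat u,\hat s).
\]
Then $\tau=\tau^-+O(2^{-n})$, and Lemma~\ref{lem:past} gives
\begin{equation}\label{eq:two-informations}
 I(\hat u;(\hat s,\tau))+I(\hat s;(\hat u,\sigma))=o(n).
\end{equation}

\emph{Smoothing.} Let $\NN$ be a standard Gaussian and let $\log r$ be uniform in $[-n\log2,0]$, both independent of the rest. Suppressing the conditioning on $r$, put
\[
 \alpha(v,\hat u)=\EE[\NN\mid\sigma+r\NN=v,\ \hat u],\qquad
 \beta(v,\hat s)=\EE[\NN\mid\tau+r\NN=v,\ \hat s].
\]
De Bruijn's identity says that the differential entropy of $\tau+r\NN$ given $\hat s$ has derivative $\EE[\beta^2\mid r]$ with respect to $\log r$. Integrating gives
\begin{equation}\label{eq:debruijn}
 H(\tau\mid\hat s)\ge n\log2\,(1-\EE\beta^2).
\end{equation}
We shall show that $\EE\beta^2\to0$. Both $\alpha$ and $\beta$ are conditional expectations of $\gamma=\EE[\NN\mid\sigma+r\NN,\hat u,\hat s]$. The same identity and \eqref{eq:two-informations} give
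\[
 n\log2\ \EE(\gamma-\alpha)^2=I(\sigma+2^{-n}\NN;\hat s\mid\hat u)-I(\sigma+\NN;\hat s\mid\hat u)=o(n),
\]
and likewise for $\beta$. Hence
\begin{equation}\label{eq:scores}
 \alpha(\sigma+r\NN,\hat u)-\beta(\sigma-\Phi_n(\hat u,\hat s)+r\NN,\hat s)\to0\quad\text{in probability}.
\end{equation}

\emph{Resampling the past.} Let $s'$ be a copy of $\hat s$, independent of it given $(\hat u,\sigma)$. By the absence of atoms, $1/|\hat s-s'|$ is bounded in probability as $n\to\infty$. Put $\mathcal A=(\hat s,s',\tau)$. Then
\[
 I(\hat u;\mathcal A)\le I(\hat u;(\hat s,\tau))+I(s';(\hat u,\sigma))=o(n).
\]
Let $I_k$ be the dyadic interval of length $2^{-k}$ containing $u$. Call a level $k\le n'-k_0$ \emph{$\eta$-full} if each dyadic subinterval of $I_k$ of level $k+k_0$ has probability at least $\eta$ given $(I_k,\mathcal A)$. We claim that the expected number of other levels is at most $(\epsilon(\eta)+o(1))n$, where $\epsilon(\eta)\to0$ as $\eta\to0$.

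First replace $\mathcal A$ by $(s,\tau^-)$. Once $k$ is large, the least of these probabilities is at least
\[
 \inf\bigl\{\varpi_z^+(J):J\subset[-C2^{-k},C2^{-k}],\ |J|=2^{-k-k_0}/C\bigr\}\big/\varpi_z^+[-C2^{-k},C2^{-k}],
\]
where $J$ ranges over intervals. This variable is positive, and its law does not depend on $k$. So the claim holds for $(s,\tau^-)$. Both $\mathcal A$ and $(s,\tau^-)$ have mutual information $o(n)$ with $\hat u$. By the chain rule and Pinsker's inequality, conditioning on either changes the law of $I_{k+k_0}$ given $I_k$ by $o(1)$ in total variation, in the mean and on average over $k$. This proves the claim.

\emph{Resampling the future.} Fix a small $\delta>0$. Let $k$ be the first level with $\osc_{I_k}\Phi_{\hat s,s'}\le\delta r$. H\"older continuity gives $k\le n'-k_0$, and $k\to\infty$ in probability. By Lemma~\ref{lem:osc}, for given $(\hat u,\mathcal A)$ each large level is chosen on an interval of values of $\log r$ of length at most $\log C_0$. Thus $k$ is $\eta$-full with probability at least $1-C\epsilon(\eta)-o(1)$.

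Let $u'$ be a copy of $\hat u$, independent of it given $(\mathcal A,r,I_k)$, and put $\sigma'=\tau+\Phi_n(u',\hat s)$. The four triples
\[
 (\hat u,s',\sigma),\qquad(\hat u,\hat s,\sigma),\qquad(u',\hat s,\sigma'),\qquad(u',s',\sigma')
\]
have the same joint law with $(r,\NN)$. Apply \eqref{eq:scores} to each. With $v=\sigma-\Phi_n(\hat u,s')+r\NN$ we get
\[
 \beta(v+\Delta,s')-\beta(v,s')\to0\quad\text{in probability},\qquad
 \Delta=\Phi_{\hat s,s'}(\hat u)-\Phi_{\hat s,s'}(u')+O(2^{-n}).
\]
Note that $2^{-n}/r\to0$ in probability. By Lemma~\ref{lem:osc}, there is a subinterval of level $k+k_0$ such that $\delta/(4C_0)\le|\Delta|/r\le2\delta$ whenever $u'$ lies in it. At an $\eta$-full level this has conditional probability at least $\eta$. Put $b(t)=\beta(v+rt,s')$. Since $\eta$ is arbitrary, with probability tending to one there is a $t$ with
\[
 \delta/(4C_0)\le|t|\le2\delta,\qquad b(t)-b(0)=o(1).
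\]

Let $\EE'$ denote expectation given $(v,s',r)$. Bayes' formula gives $b(t)=t+\EE'[\NN e^{-t\NN}]/\EE'[e^{-t\NN}]$. Thus $\sup_{|t|\le1}|b''|$ is bounded in terms of $\EE'e^{2|\NN|}$, which has bounded mean. Letting $n\to\infty$ and then $\delta\to0$, we see that $b'(0)\to0$ in probability. But $b'(0)=1-\EE'\NN^2+(\EE'\NN)^2$ is bounded in $L^2$ and has mean $\EE\beta^2$. Hence $\EE\beta^2\to0$.

We now remove the conditioning on $\rho_1$. Since $H(\tau)\le n\log2+O(1)$, \eqref{eq:debruijn} gives $I(\rho_1;\tau\mid\hat s)=o(n)$. The last assertion of Lemma~\ref{lem:past} and the chain rule complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:independent}]
Let $\mathcal I$ be the class of probability measures with $I([\rho_1]_n;[\rho_2]_n)=o(n)$. This mutual information lies between $0$ and $Cn$. For a mixture of two measures it differs from the corresponding average by at most $2\log2$. Hence $\mathcal I$ is closed under countable mixtures, under limits in total variation, and under passage to absolutely continuous measures.

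Let $\varpi$ be as in Lemma~\ref{lem:flow}, and let $\gamma$ be uniform on $[-R,R]^2$. We show that $\varpi*\gamma\in\mathcal I$. Let $\Xi_1$ record $(u,\tau^+)(\rho_1)$ and let $\Xi_2$ record $(s,\tau^-)(\rho_2)$, both to precision $2^{-Cn}$. Then $I(\Xi_1;\Xi_2)=o(n)$. Choose a point $\rho^*$ for each value of $\Xi_1$. By \eqref{eq:parameters}, there is a bounded $x_0$ such that $\rho_1n_x$ is within $2^{-n}$ of $\rho^*n_{x+x_0}$ for $|x|\le R$. Given $(\rho_1,\rho_2)$, the law of $[\rho_1n_x]_n$ is therefore at most $C_R$ times a probability law depending only on $\Xi_1$. The same holds for $[\rho_2\bar n_y]_n$ and $\Xi_2$, and these two variables are conditionally independent. Mutual information is at most the relative entropy with respect to any product measure. It follows that theirs is at most $I(\Xi_1;\Xi_2)+2\log C_R$.

Exchanging the factors and reversing time gives the same conclusion if $\supp\varpi_z^-=\RR$ almost everywhere. Now take $\varpi$ from Lemma~\ref{lem:invariant}. Each of the sets $\{\supp\varpi^\pm_z=\RR\}$ is invariant and, modulo null sets, is a union of the corresponding orbits. Restriction to it does not change those leafwise measures. The two sets cover $\varpi$, so $\varpi*\gamma_0\in\mathcal I$. Finally, $\nu\ll\bar\nu\ll\varpi*\gamma_0$.
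\end{proof}

\section{An uncertainty principle with a random dilation}\label{sec:uncertainty}

This section concerns only $L^2(\RR)$. Fourier transforms with a generic dilation are discussed for discrete Cantor sets in \cite[Section~4]{Dy}. Here we bound the dimension of a space that nearly contains the given vectors. The bound improves each time the range of scales is doubled, until the dimension is less than one.

Fix $0<\delta<1$ and an integer $j_0>60/(1-\delta)$, and put $d=2^{j_0}+3$. Let $B\to\infty$ through the integers and put $N=B^d$. A \emph{thin tree} is a family of $B$-adic subintervals of $[0,1)$, of levels $0,\dots,d$, that contains $[0,1)$, is closed under taking parents, and in which each interval has at most $B^\delta$ children.

For each $B$, suppose that we are given a random variable $\omega$ with finitely many values, a number $c$ uniform in $[1,2)$, and a random unit vector $\psi\in L^2(\RR)$. They need not be independent. Let $\mathcal X,\mathcal Y$ be thin trees depending on $\omega$.

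Choose $\vartheta\in C_c^\infty(0,1)$ with $0\le\vartheta\le1$, $|\vartheta'|\le CB$ and $\vartheta=1$ on $[1/B,1-1/B]$. Write $\vartheta_I$ for its affine copy on an interval $I$. For $0\le k\le d-3$ define an isometry from $L^2(\RR)$ into $L^2(\RR^2)$ by
\[
 \mathcal B_kf(x,y)=(cN)^{1/2}\bigl\langle f,W(x,cNy)\DD_{-t_k}G\bigr\rangle,\qquad t_k=(k+\tfrac32)\log B .
\]
Let $\PP_k$ be the law of $(\omega,c,x,y)$ when $(x,y)$ is drawn with density $|\mathcal B_k\psi|^2$. Put $k^*=d-3-k$.

\begin{proposition}\label{prop:fup}
The following two conditions cannot both hold for every $0\le k\le d-3$.
\begin{enumerate}
\item[(H1)] With $\PP_k$-probability tending to one, there is an $I\in\mathcal X$ with $\vartheta_I(x)=1$ at each level up to $k$, and a $J\in\mathcal Y$ with $\vartheta_J(y)=1$ at each level up to $k^*$.
\item[(H2)] There are probability vectors $p_I$ and $p'_J$ on the $B$-adic intervals of levels $k$ and $k^*$, depending only on $\omega$, with the following property. Let $S$ be any event determined by $\omega$, by the intervals $I\ni x$ and $J\ni y$ of these levels, and by the $B$-adic interval of length $B^{-d-1}$ containing $c$. If $\int_1^2\sum_{I,J}p_Ip'_J\mathbf 1_S\,dc=O(1/B)$ uniformly in $\omega$, then $\PP_k(S)\to0$.
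\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that both hold. A \emph{cell} of size $\ell\ge0$ is a pair $(I,J)\in\mathcal X\times\mathcal Y$ whose levels have sum $d-3-\ell$. Thus $N|I||J|=B^{\ell+3}$. Put
\[
 E_I=\vartheta_I(q),\qquad F_J=\vartheta_J(D/cN),\qquad \psi_{IJ}=E_IF_J\psi .
\]
For families indexed by all cells of given levels, $f\approx f'$ means that $\EE\sum\|f_{IJ}-f'_{IJ}\|^2\to0$.

\emph{Localization.} Let $I$ range over one level at most $k$, and $J$ over one level at most $k^*$. The maps $(\vartheta_I)_I$ and $(\vartheta_J)_J$ into $\ell^2$ vary by $O(B^{-1/2})$ over the widths of the Gaussian in $\mathcal B_k$. Plancherel's theorem gives
\[
 \sum_I\|\mathcal B_kE_If-\vartheta_I(x)\mathcal B_kf\|^2+\sum_J\|\mathcal B_kF_Jf-\vartheta_J(y)\mathcal B_kf\|^2\le CB^{-1}\|f\|^2 .
\]
The same bound holds for a sum of cutoffs of one level. By (H1), the cutoffs act on $\mathcal B_k\psi$ as indicator functions, up to $o(1)$. Hence $\EE\sum\|\psi_{IJ}\|^2\to1$. For the subcells $(I',J')$ of $(I,J)$ at any given levels,
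\begin{equation}\label{eq:nesting}
 E_{I'}F_{J'}\psi_{IJ}\approx\psi_{I'J'},\qquad
 \sum_{I'}E_{I'}\psi_{IJ}\approx\psi_{IJ}\approx\sum_{J'}F_{J'}\psi_{IJ}.
\end{equation}
For cells of size zero and $S$ as in (H2), we also have $\mathbf 1_S\psi_{IJ}\approx0$.

Write $e(t)=e^{2\pi it}$, and let $x_I,y_J$ denote left endpoints. We move each cell to the origin by putting
\[
 T_{IJ}f(q)=e(-cNy_Jq)f(q+x_I),\qquad f_{IJ}=T_{IJ}\psi_{IJ}.
\]
For a subcell let $\Theta^c_{I'J'}=T_{I''J''}E_{I''}F_{J''}$, where $I''=I'-x_I$ and $J''=J'-y_J$. Then \eqref{eq:nesting} gives
\begin{equation}\label{eq:phases}
 f_{I'J'}\approx e\bigl(cNy_J(x_{I'}-x_I)\bigr)\,\Theta^c_{I'J'}f_{IJ}.
\end{equation}
The column $\Theta^c=(\Theta^c_{I'J'})$ is a contraction that nearly preserves the norm of the family $f_{IJ}$. Hence $(\Theta^c)^*\Theta^cf_{IJ}\approx f_{IJ}$. If $(I,J)$ has size $\ell$, differentiation gives
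\begin{equation}\label{eq:slow}
 \|\partial_c\Theta^c\|\le CB^{\ell+3}.
\end{equation}

\emph{The induction.} Let $\mathrm A(\ell,r)$ be the following statement. At each pair of levels of size $\ell$ there are subspaces $V_{IJ}\subset L^2(\RR)$ of dimension at most $B^r$, whose orthogonal projections satisfy $\Pi_{IJ}f_{IJ}\approx f_{IJ}$. They depend only on $I,J,\omega$ and the $B$-adic interval of length $B^{-\ell-4}$ containing $c$.

For size one, $f_{IJ}\approx\Theta^c_{IJ}f_{IJ}$ and $\|\Theta^c_{IJ}\|_{\HS}^2\le2B^4$. Round $c$ using \eqref{eq:slow}, and keep the left singular vectors with singular value at least $B^{-1/2}$. This proves $\mathrm A(1,6)$. We shall show that, for $2\ell\le d-3$,
\begin{equation}\label{eq:step}
 \mathrm A(\ell,r)\ \Longrightarrow\ \mathrm A(2\ell,r'),\qquad r'=2r+9-(1-\delta)\ell/2 .
\end{equation}
Iteration gives $\mathrm A(2^j,r_j)$ with $2^{-j}r_j\le15-j(1-\delta)/4$. At $j=j_0$ the exponent is negative, so the subspace is zero. But there is then only one cell, and its vector has norm tending to one. This is the required contradiction.

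\emph{Rows and columns.} To prove \eqref{eq:step}, put $L=B^\ell$. Fix $\omega$, a cell $(I,J)$ of size $2\ell$, and a $B$-adic interval $\Lambda$ of values of $c$ of length $B^{-\ell-4}$. Let $c_0$ be its left endpoint. Let $I_i\subset I$ and $J_j\subset J$ be the tree intervals $\ell$ levels further down, numbered by their positions $0\le i,j<L$. Consider the array $v=(v_{ij})=\Theta^cf_{IJ}$, indexed by the cells $(I_i,J_j)$ of size zero.

The cells $(I_i,J)$ and $(I,J_j)$ have size $\ell$. By \eqref{eq:nesting}, we may assume that $V_{I_iJ}$ consists of functions supported in $X_i$, the union of the tree intervals $\ell$ levels below $I_i$, translated by $-x_{I_i}$. To arrange this, multiply the subspace by $\mathbf 1_{X_i}$. Define $Y_j$ in the same way from $J_j$. We may assume that the functions in $V_{IJ_j}$ have spectrum in $c_0NY_j$, since replacing $c$ by $c_0$ changes the translated frequency cutoffs by $o(1)$.

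Let $P_i=\Theta^{c_0}\Pi_{I_iJ}(\Theta^{c_0})^*$, where $\Theta^{c_0}$ maps the cell $(I_i,J)$ to its subcells $(I_i,J_j)$. Define $R_j$ in the same way from $(I,J_j)$. These are positive contractions of trace at most $B^r$. Write $P_i(j,j')$ and $R_j(i,i')$ for their blocks, and put $P=\bigoplus P_i$ and $R=\bigoplus R_j$. Apply \eqref{eq:phases} to the three kinds of cell, noting that $N(x_{I_i}-x_I)(y_{J_j}-y_J)=B^3ij$. We obtain
\begin{equation}\label{eq:fixed}
 Pv\approx v,\qquad \Delta_cR\Delta_c^{-1}v\approx v,\qquad\text{where }(\Delta_cv)_{ij}=e(cB^3ij)v_{ij}.
\end{equation}

Thinness makes the blocks near the diagonal small. Put $w=BL^{1/2}$ and $\epsilon=CB^5L^{-(1-\delta)/2}$. We claim that
\begin{equation}\label{eq:band}
 \sum_{j'}\|P_i(j',j)\|_{\HS}^2\le\tr P_i(j,j),\qquad
 \sum_{|j'-j|\le w}\|P_i(j',j)\|_{\HS}^2\le\epsilon\tr P_i(j,j),
\end{equation}
and likewise for $R_j$. The first bound follows from $P_i^2\le P_i$. The second sum is at most $\|\mathbf 1_\Omega(D)\mathbf 1_{X_i}\|^2\tr P_i(j,j)$, where $\Omega$ is an interval of length $2(2w+1)B^3/|I_i|$. A function with spectrum in $\Omega$ is reproduced by a Schwartz kernel of width $1/|\Omega|$. So this squared norm is at most a constant times the largest density of $X_i$ in an interval of length $1/|\Omega|$.

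Measured in units of $|I_i|/L$, that length is $\varkappa\ge L^{1/2}/(6B^4)$. If $\varkappa\ge1$, such an interval meets at most $2(B\varkappa)^\delta$ of the intervals forming $X_i$. The density is thus at most $2B\varkappa^{\delta-1}$, a bound that is trivial if $\varkappa<1$. This proves \eqref{eq:band}. For $R_j$ we exchange position and frequency, using that $F_{J''}$ commutes with $\mathbf 1_{c_0NY_j}(D)$.

Let $p_i,p'_j$ be the vectors of (H2) for the cells $(I_i,J_j)$, conditioned on $I$ and $J$. If $I$ or $J$ has weight zero, use any probability vector. Let $\Sigma$ be the projection onto those pairs $(i,j)$ for which
\begin{equation}\label{eq:retained}
 \tr P_i(j,j)\le B^{r+1}p'_j,\qquad \tr R_j(i,i)\le B^{r+1}p_i .
\end{equation}
The other pairs have $p\otimes p'$-measure at most $2/B$, so $\Sigma v\approx v$ by (H2). Put $P'=\Sigma P\Sigma$, $R'=\Sigma R\Sigma$, and
\[
 A_c=(P')^{1/2}\Delta_cR'\Delta_c^{-1}(P')^{1/2}.
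\]
Then $0\le A_c\le1$, and \eqref{eq:fixed} gives $A_cv\approx v$.

\emph{Averaging the dilation.} For every real $c$,
\[
 \tr A_c^2=\sum_{i,i',j,j'}\tr\bigl[P'_i(j,j')R'_{j'}(i,i')P'_{i'}(j',j)R'_j(i',i)\bigr]\,e\bigl(cB^3(i-i')(j'-j)\bigr)\ge0 .
\]
Majorize $\mathbf 1_\Lambda$ by a nonnegative function of integral $O(|\Lambda|)$ with spectrum in $[-B^{\ell+4},B^{\ell+4}]$. On integration only the terms with $|i-i'||j-j'|\le BL$ remain. For these, $|i-i'|\le w$ or $|j-j'|\le w$. Each trace is at most
\[
 \tfrac12\|P'_i(j,j')\|_{\HS}^2\|R'_j(i',i)\|_{\HS}^2+\tfrac12\|P'_{i'}(j',j)\|_{\HS}^2\|R'_{j'}(i,i')\|_{\HS}^2
\]
in absolute value, and the two halves have the same sum. By \eqref{eq:band} and \eqref{eq:retained},
\[
 \frac1{|\Lambda|}\int_\Lambda\tr A_c^2\,dc\le C\epsilon\sum_{i,j}B^{2r+2}p_ip'_j\le CB^{r'-2}.
\]

Divide $\Lambda$ into $B$-adic intervals of length $B^{-2\ell-4}$. All but a fraction $O(B^{-2})$ of them contain a point $c_1$ with $\tr A_{c_1}^2\le B^{r'}/4$. On such an interval, let $V_{IJ}$ be the image under $(\Theta^{c_1})^*$ of the spectral subspace $\{A_{c_1}\ge1/2\}$. Its dimension is at most $B^{r'}$. Replacing $c$ by $c_1$ changes $\Delta_c$ and $\Theta^c$ by $O(1/B)$. Thus $A_{c_1}v\approx v$ and $(\Theta^{c_1})^*v\approx f_{IJ}$, which give $\Pi_{IJ}f_{IJ}\approx f_{IJ}$ there. On the remaining intervals put $V_{IJ}=0$. By (H2) their contribution to $v$, and hence to $f_{IJ}$, tends to zero. This proves \eqref{eq:step}.
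\end{proof}

\section{Equidistribution of one end and the two signs}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
Consider the set of pairs for which the forward averages of $\rho_1$ and the backward averages of $\rho_2$ converge for every continuous function. It is invariant under $\RR^2$ and has full measure for the invariant measure of Lemma~\ref{lem:invariant}. It therefore has full $\nu$-measure.

Suppose that the theorem fails. Then there are smooth $b_1,b_2$ of $m'$-mean zero such that the set
\[
 \mathcal E=\Bigl\{\lim_{T\to\infty}\frac1T\int_0^Tb_1(\rho_1a_t)\,dt>1,\quad
 \lim_{T\to\infty}\frac1T\int_0^Tb_2(\rho_2a_{-t})\,dt>1\Bigr\}
\]
has positive measure. This set is invariant under $\RR^2$ and $a_t$. Hence $\Psi(\mathcal E)$ commutes with all $W(w)$ and is a positive scalar. Restricting $\Psi$ to $\mathcal E$ and normalizing gives another covariant coupling. We may thus assume that $\nu(\mathcal E)=1$. We shall construct data satisfying (H1) and (H2).

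\emph{The trees.} For $\omega=(\omega_1,\omega_2)\in X\times X$, define $\mathcal X$ by keeping a child of an interval of level $j$ if it contains an $x$ with
\[
 \int_{j\log B}^{(j+1)\log B}b_1(\omega_1n_xa_{-t})\,dt>\tfrac12\log B .
\]
Define $\mathcal Y$ in the same way using $b_2(\omega_2\bar n_ya_t)$.

For an Anosov geodesic flow, the volume of the set where a time average of a continuous function deviates from its mean by a fixed amount decays exponentially \cite[Section~3]{Ki}. Apply this to $b_1U$ and change time. For some $\gamma>0$ we get
\[
 m'\Bigl\{\rho:\int_0^{\log B}b_1(\rho a_{-t})\,dt>\tfrac14\log B\Bigr\}\le CB^{-\gamma}.
\]
By \eqref{eq:commute}, the map $a_{-j\log B}$ carries an interval of level $j$ to a unit arc $\rho n_{[0,1)}$. Each kept child becomes an arc $\rho n_{I}$ with $|I|=1/B$. On the box $\{\rho n_xa_t\bar n_y:x\in I,\ |t|,|y|\le1\}$ the integral above varies by $O(1)$. These boxes have measure at least $c/B$ and bounded overlap. Hence at most $CB^{1-\gamma}$ children are kept. The same holds for $\mathcal Y$. Both trees are thin for some $\delta<1$ independent of $\omega$ and $d$. Choose $d$ as in Section~\ref{sec:uncertainty}.

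\emph{The random vector.} Fix a real $\eta\in C_c^\infty(0,1)$ with $\int\eta^2=1$. Take $(z,\psi)$ from \eqref{eq:random} with $Q=N^{-1/2}\eta(q)\eta(D/N)$, and write $z=(\rho_1,\rho_2)$. Let $c$ be independent of $(z,\psi)$. Let $\omega$ be the pair $(\rho_1,\rho_2a_{-\log cN})$, rounded to precision $N^{-C}$ with $C$ large.

Fix $k$. Put $G_w=W(w)\DD_{-t_k}G$ for $w=(x,\xi)$. Its width is $o(1)$ in position and $o(N)$ in frequency. Thus $N^{1/2}Q^*G_w-\eta(x)\eta(\xi/N)G_w\to0$ in $L^2$, uniformly in $w$. Both terms have squared norms of integral $N$ over $w\in\RR^2$, and the second is supported in a set of area $N$. It follows that
\[
 \int\bigl\|Q^*G_w-N^{-1/2}\eta(x)\eta(\xi/N)G_w\bigr\|^2\,dw\to0 .
\]
By \eqref{eq:random} and \eqref{eq:covariant}, we may therefore compute $\PP_k$, up to $o(1)$ in total variation, from the following model. The variables $\zeta=(\zeta_1,\zeta_2)$, $x$, $\xi$ and $c$ are independent. The law of $\zeta$ is $\nu$, both $x$ and $\xi/N$ have density $\eta^2$, and
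\[
 y=\xi/(cN),\qquad z\cdot(x,\xi)=\zeta a_{t_k}.
\]
Since $t_k+t_{k^*}=\log N$, the points $\omega_1$ and $\omega_2$ are the roundings of
\begin{equation}\label{eq:model}
 \zeta_1a_{t_k}n_{-x}\qquad\text{and}\qquad \zeta_2a_{-\log c}\,a_{-t_{k^*}}\bar n_{-y}.
\end{equation}

\emph{Condition \textup{(H1)}.} For $0\le t\le\log N$, the point $\omega_1n_xa_{-t}$ is within $o(1)$ of $\zeta_1a_{t_k-t}$. For $j<k$, the integral defining the tree is thus taken along the forward orbit of $\zeta_1$, between the times $(k-j+\frac12)\log B$ and $(k-j+\frac32)\log B$. Since $\zeta\in\mathcal E$, it exceeds $\frac12\log B$ with probability tending to one. The same applies to $y$ and the backward orbit of $\zeta_2$. Both $x$ and $y$ have bounded densities. So they fall in the first or last child of a $B$-adic interval with probability $O(1/B)$ at each level. This proves (H1).

\emph{Condition \textup{(H2)}.} Put $\Xi_1=(\omega_1,I)$ and $\Xi_2=(\omega_2,J)$, where $I\ni x$ and $J\ni y$ have levels $k$ and $k^*$. Let $\Lambda$ be the $B$-adic interval of length $B^{-d-1}$ containing $c$. Take $n$ to be a large multiple of $\log B$. By \eqref{eq:model}, $([\zeta_1]_n,x)$ almost determines $\Xi_1$, and $([\zeta_2]_n,\xi,c)$ almost determines $(\Xi_2,\Lambda)$. Proposition~\ref{prop:independent} gives
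\[
 I(\Xi_1;(\Xi_2,\Lambda))=o(\log B).
\]

The variable $\Xi_2$ takes $B^{O(1)}$ values and is a function of $(\zeta_2a_{-\log c},y)$. Given $c$, the law of this pair is the product of the second marginal of $\nu_{\DD_{\log c}G}$ and $c\,\eta(cy)^2dy$. It does not depend on $B$ and is continuous in $c$ in total variation. Divide $[1,2)$ into a fixed number of intervals on which this law varies by at most $\epsilon$. Continuity of entropy gives $I(\Xi_2;c)\le C\epsilon\log B+O_\epsilon(1)$. Hence $I(\Xi_2;\Lambda)=o(\log B)$.

The law of $(\Xi_1,\Xi_2,\Lambda)$ thus has relative entropy $o(\log B)$ with respect to the product of its three marginals. Let $p$ be the law of $I$ given $\omega_1$, and $p'$ the law of $J$ given $\omega_2$. An event $S$ as in (H2) has product measure $O(1/B)$. By monotonicity of relative entropy, its probability is at most $(o(\log B)+\log2)/\log(B/C)$, which tends to zero. This proves (H2) and contradicts Proposition~\ref{prop:fup}.
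\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nodal}]
We use the cover of \cite[Section~2]{Muk} by balls $B_i$ of radius $Rh$ and centres $x_i$. The balls $4B_i$ have overlap at most $N_4$. A ball is good if $\int_{4B_i}\varphi^2\le2N_4\int_{B_i}\varphi^2$. It is shown in \cite[Sections~2 and~4.2]{Muk} that there are $c,s>0$ such that, for small $h$ and every good ball,
\[
 \int_{B_i\setminus T_{sh}}(\varphi^\pm)^2\,dV_g\ge c\int_{B_i}\varphi^2\,dV_g,\qquad
 h^3\int_{Z\cap B_i}|\nabla\varphi|^2\,dS_g\ge c\int_{B_i}\varphi^2\,dV_g .
\]
Take $f\in C_c(\Omega)$ with $0\le f\le1$. The sum of $f(x_i)\int_{B_i}\varphi^2$ over all balls is at least $\int f\varphi^2-o(1)$. Over the balls that are not good it is at most $\frac12\int f\varphi^2+o(1)$. Multiply the two estimates by $f(x_i)$ and sum over the good balls. By bounded overlap, each quantity in the corollary is at least $c'\int f\varphi^2-o(1)$. Apply Theorem~\ref{thm:main} and let $f$ increase to $\mathbf 1_\Omega$.
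\end{proof}

\end{document}
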